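\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmks}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Zhat}{\hat{\mathbf Z}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\kbar}{\bar k}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\sE}{\mathcal E}
\newcommand{\sD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\title{On birational sections in Mordell--Weil rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G32; Secondary 11G05, 11G30, 14G05}

\begin{document}

\begin{abstract}
Let $X$ be a curve over an arbitrary number field $k$, and suppose that $X$ maps onto an elliptic curve of rank at most one with finite Tate--Shafarevich group. We prove the birational section conjecture for $X$: every section of $G_{k(X)}\to G_k$ comes from a rational point. The same is true of the Selmer sections of the fundamental group of any small enough open subset of $X$. The main step, which is valid in any rank, bounds the divisibility of the Kummer class of a section.
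\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, proper and geometrically connected curve over a number field~$k$, and write $G_K$ for the absolute Galois group of a field $K$. Grothendieck's section conjecture \cite{gtof} concerns the exact sequence
\begin{equation}\label{pi}
1\longrightarrow \pi_1(W\otimes_k\kbar)\longrightarrow \pi_1(W)\longrightarrow G_k\longrightarrow 1
\end{equation}
attached to a hyperbolic open subset $W\subseteq X$. It predicts that every section is \emph{geometric}, that is, has its image in a decomposition group of a rational point of~$X$. The birational section conjecture \cite{koenigsmann} makes the same prediction, whatever the genus of $X$, for the sections of
\begin{equation}\label{bir}
1\longrightarrow G_{\kbar(X)}\longrightarrow G_{k(X)}\longrightarrow G_k\longrightarrow 1.
\end{equation}
We call these \emph{birational sections}. Koenigsmann proved the $p$-adic analogue of the birational conjecture. It follows that birational sections are \emph{Selmer}, meaning geometric over every completion of $k$.

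Over number fields, three kinds of results are known. First, Esnault and Wittenberg \cite{ew} showed that the abelianisation of \eqref{bir} splits exactly when $X$ has a divisor of degree $1$, provided the Tate--Shafarevich group of the Jacobian is finite. Secondly, the conjecture holds if $X$ has a nonconstant map to an abelian variety of rank \emph{zero} with finite Tate--Shafarevich group (Stoll \cite[Th.~8.6, Rem.~8.9]{stoll}; see also \cite{hs}, \cite{saidi}). Thirdly, a birational section is geometric if it satisfies a supplementary hypothesis. For Hoshi \cite{hoshi} and Stix \cite{stix}, the hypothesis is that its local points are integral, and $k$ is imaginary quadratic or totally real (in \cite{hoshi}, imaginary quadratic or $\Q$). For Steklov \cite{steklov}, it is that an associated Galois representation is finitely ramified, and $k=\Q$. For Bresciani \cite{bresciani}, it is that the section remains birational over $k(t)$.

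Positive rank presents a difficulty which is absent in rank zero. If $E$ is an elliptic curve with finite Tate--Shafarevich group, a birational section of $E$ yields an element of $E(k)\otimes\Zhat$. This group is uncountable as soon as $E(k)$ is infinite, and one must show that the element lies in $E(k)$. The local points of the section might meet a given divisor modulo infinitely many primes. Stix \cite[Th.~B]{stix} showed that for a noncuspidal section these primes have density zero, but the known criteria require them to be finite in number.

We overcome this difficulty in rank one, over every number field. Our main result (Theorem~\ref{main}) is the following. \emph{Suppose that $X$ has a nonconstant map to an elliptic curve $E$ over $k$ with finite Tate--Shafarevich group, and that $E(k)$ has rank at most one over $\End_k(E)$. Then every birational section of $X$ is geometric, and so is every Selmer section of \eqref{pi} when $W$ is small enough.} This applies to $X=E$. We know of no earlier published proof of the birational section conjecture for a curve with infinitely many rational points. The hypotheses can be verified, for instance, over imaginary quadratic fields (Corollary~\ref{heegner}). Combined with the $p$-adic section conjecture, of which a proof has been announced \cite{openai}, the theorem gives Grothendieck's conjecture itself for these affine curves~$W$.

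In \S\ref{seclocal} we attach to a Selmer section a field $F$ whose points specialise at all places of $k$. We then extend the integrality criterion of Hoshi and Stix to arbitrary number fields (Theorem~\ref{integral}).

The heart of the paper is \S\ref{secdiv}. There we show that the Kummer class of a section can be divided by only finitely many integers prime to a fixed $p$, unless its local point at a suitable place is torsion (Theorem~\ref{divis}). Each division produces a new point of $E(F)$. By a descent in the style of Darmon and Granville \cite{dg}, all these points lift to finitely many curves of genus $\geq 2$. To these curves we apply the Mordell-type theorem for Selmer sections of Betts and Stix \cite{bs}, which builds on the work of Lawrence and Venkatesh \cite{lv}.

In \S\ref{secmain} we deduce the main theorem. In rank one, a local point meets the origin modulo a large prime only if the Kummer class is highly divisible, so \S\ref{secdiv} supplies the integrality required in \S\ref{seclocal}. We also show, with no hypothesis on the rank or on the Tate--Shafarevich group, that a birational section is geometric as soon as its $\ell$-adic Kummer class is rational for a single prime $\ell$ (Theorem~\ref{oneprime}).

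We do not prove the birational section conjecture for all curves. The method does not reach elliptic curves of rank $\geq 2$, nor the projective line (see Remarks~\ref{final}).

\section{Local points of sections and an integrality criterion}\label{seclocal}

Let $k$ be a number field of degree $d$, and let $X$ be a smooth, proper and geometrically connected curve over $k$. We treat \eqref{pi} and \eqref{bir} together by letting $W$ denote either a dense open subset of $X$ or its generic point. Thus $\pi_1(W)=\Gal(\Omega/k(X))$, where $\Omega$ is a maximal algebraic extension of $k(X)$ unramified over $W$.

Let $s\colon G_k\to\pi_1(W)$ be a section, and let $F\subset\Omega$ be the fixed field of its image. Then $\Omega=F\otimes_k\kbar$ and $\Gal(\Omega/F)=G_k$. The \emph{neighbourhoods} of $s$ are the normalisations $X'$ of $X$ in the finite subextensions of $F/k(X)$. They are geometrically connected over $k$. We write $W'\subseteq X'$ for the inverse image of $W$, and we set $X_s=\varprojlim X'$.

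The section $s$ is geometric if and only if $X_s(k)\neq\emptyset$. It is Selmer if and only if $X_s(k_v)\neq\emptyset$ for every place $v$. By compactness, the latter amounts to $X'(k_v)\neq\emptyset$ for all $X'$ and all $v$. For these facts, see \cite[\S2]{stix}. Every birational section is Selmer (\cite[Cor.~2.6]{koenigsmann}, \cite[Prop.~1]{stix}).

From now on $s$ is a Selmer section, and we fix a point of $X_s(k_v)$ for each $v$. If $Y$ is a proper $k$-scheme, any $y\in Y(F)$ is represented by a morphism $X'\to Y$. It therefore has a \emph{specialisation} $y_v\in Y(k_v)$, which is functorial in $Y$. For $Y=\mathbf P^1$, specialisation is a $k$-place $F\to k_v\cup\{\infty\}$. We denote by $x\in X(F)$ the generic point of $X$. We say that $s$ has \emph{finite support} if there is a finite subscheme $Z\subset X$ with $x_v\in Z(k_v)$ for all finite $v$.

\begin{lem}\label{torsor}
Let $y\in Y(F)$ be represented by $X'\to Y$. Let $V\subseteq Y$ be an open subset containing the image of $W'$, and let $T\to V$ be a torsor under a finite $k$-group $G$. The class of the fibre $T_y$ in $H^1(F,G)$ comes from a unique $c\in H^1(k,G)$. If $V=Y$, the class of $T_{y_v}$ is the image of $c$ in $H^1(k_v,G)$ for every $v$.
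\end{lem}

\begin{proof}
The pullback of $T$ to $W'$ is \'etale, so $T_y$ has an $\Omega$-point. The torsors with this property are classified by $H^1(\Gal(\Omega/F),G(\Omega))=H^1(k,G)$. If $V=Y$, the twist of $T$ by $c$ is proper over $k$. It has an $F$-point above $y$, which specialises to a $k_v$-point above $y_v$.
\end{proof}

We record two cases of this lemma. First, if a rational function $u$ on $X'$ is invertible on $W'$, then
\begin{equation}\label{kummer}
u\in k^\star F^{\star n}\qquad\text{for every } n\geq 1.
\end{equation}

Secondly, let $A$ be an abelian variety over $k$. Let $TA=\varprojlim A[n]$, and let $\delta$ denote the Kummer maps, with values in $H^1(-,TA)$. Every $y\in A(F)$ has a \emph{Kummer class} $\kappa(y)\in H^1(k,TA)$. Its image over $F$ is $\delta(y)$, and its image over $k_v$ is $\delta(y_v)$. The map $\kappa$ is additive, is functorial in $A$, and extends $\delta\colon A(k)\to H^1(k,TA)$. Since $\kappa(y)$ lies in the inverse limit of the Selmer groups of $A$, we have
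\begin{equation}\label{sha}
\kappa(y)\in A(k)\otimes\Zhat\quad\text{if the Tate--Shafarevich group of $A$ is finite.}
\end{equation}
Moreover, for an isogeny $\pi\in\End_k(A)$,
\begin{equation}\label{divide}
\kappa(y)\in\pi H^1(k,TA)\quad\text{implies}\quad y\in\pi A(F).
\end{equation}
Indeed, the image of $\kappa(y)$ in $H^1(F,TA/\pi TA)=H^1(F,A[\pi])$ is the class of the torsor $\pi^{-1}(y)$.

The next two lemmas express theorems of Stoll and of Betts and Stix in terms of $F$. The first is essentially contained in \cite[\S3]{stix}.

\begin{lem}\label{support}
If $X$ has genus $\geq 1$ and $s$ has finite support, then $s$ is geometric.
\end{lem}

\begin{proof}
Stoll's theorem \cite[Th.~8.2]{stoll} applies to an adelic point of a proper curve of genus $\geq1$ which survives descent under all finite $k$-groups. It states that if such a point lies on a fixed finite subscheme at a set of places of density $1$, then it agrees with a rational point at all finite places.

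Let $x'\in X'(F)$ be the generic point of a neighbourhood. By Lemma~\ref{torsor}, the adelic point $(x'_v)$ survives finite descent. At the finite places it lies on the inverse image of $Z$. It therefore comes from a point of $X'(k)$. These rational points are compatible as $X'$ varies, so $X_s(k)\neq\emptyset$.
\end{proof}

Following \cite[Def.~2.7]{lv}, a finite place of $k$ is called \emph{friendly} if it is unramified over $\Q$ and satisfies the following condition when $k$ contains a CM field: it lies above a place of $K^+$ which is inert in $K$, where $K$ is the largest CM subfield of $k$ and $K^+$ is the maximal totally real subfield of $K$. By Chebotarev's theorem there are infinitely many friendly places.

\begin{lem}\label{mordell}
Let $Y$ be a smooth, proper and geometrically connected curve of genus $\geq2$ over $k$, and let $v$ be a friendly place. Then $\{y_v\,;\,y\in Y(F)\}$ is finite.
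\end{lem}

\begin{proof}
Betts and Stix prove that the Selmer sections of $\pi_1(Y)\to G_k$ have only finitely many local points in $Y(k_v)$. This is \cite[Th.~A]{bs} when $k$ contains no CM field. In general it is the conjunction of assertions (1) and (2) of \cite[\S1.1]{bs}, which cover all self-conjugate places and in particular all friendly ones.

Let $y\in Y(F)$. The pullback by $y$ of any finite \'etale cover of $Y$ is split by $\Omega$. Hence the map $G_F\to\pi_1(Y)$ factors through $\Gal(\Omega/F)=G_k$ and defines a section. The point $y$ lifts compatibly to $F$-points of all the neighbourhoods of this section. Specialising these lifts shows that the section is Selmer, with local point $y_v$ at $v$.
\end{proof}

We can now state the integrality criterion. For $k=\Q$ it is due to Hoshi \cite{hoshi} and Stix \cite{stix}, whose argument rests on the finiteness of the group of units. We reduce to this argument by taking norms.

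\begin{thm}\label{integral}
Let $D_0,\dots,D_d$ be nonzero effective divisors on $X$ whose supports are pairwise disjoint and do not meet $W$. Assume that their classes in $\Pic(X)\otimes\Q$ are proportional, and let $V$ be the complement of their union. If $x_v\in V(k_v)$ for all finite $v$, and if $x_v$ is an integral point of $V$ for almost all $v$, then $s$ has finite support.
\end{thm}

\begin{proof}
For $1\leq i\leq d$, choose $u_i\in k(X)^\star$ with divisor $a_iD_i-b_iD_0$, where $a_i,b_i>0$. The Weil restriction $R=R_{k/\Q}V$ is an affine variety over $\Q$. The norms of the $u_i$ define a morphism $\Phi=(\Phi_1,\dots,\Phi_d)\colon R\to\Gm^d$.

We claim that the fibres of $\Phi$ are finite. Over $\bar\Q$ we have $R=\prod_\sigma V^\sigma$, where $\sigma$ runs through the $d$ embeddings of $k$. Suppose that a fibre contains a curve, and let $C$ be its smooth compactification, with the resulting maps $z_\sigma\colon C\to X^\sigma$. As $R$ is affine, there is a point $t\in C$ such that some $z_\sigma(t)$ lies outside $V^\sigma$. Let $w_i\geq 0$ be the multiplicity of $\sum_\sigma z_\sigma^\star D_i^\sigma$ at $t$. Since $\Phi_i$ is constant on $C$, we have $a_iw_i=b_iw_0$. At least one of $w_0,\dots,w_d$ is positive, so all of them are. But each of the $d$ points $z_\sigma(t)$ contributes to at most one of these $d+1$ integers. This contradiction proves the claim.

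For a prime number $q$, the family $\xi_q=(x_v)_{v\mid q}$ is a point of $R(\Q_q)$. Fix $i$. By hypothesis $\Phi_i(\xi_q)$ is a $q$-adic unit for almost all $q$. Hence there is $\rho_i\in\Q^\star$ having the same $q$-adic valuation as $\Phi_i(\xi_q)$ for every $q$.

Let $n\geq1$. By \eqref{kummer} we have $u_i\in cF^{\star n}$ for some $c\in k^\star$. Specialising and taking norms gives $\Phi_i(\xi_q)\in N_{k/\Q}(c)\,\Q_q^{\star n}$ for all $q$. All the valuations of the rational number $N_{k/\Q}(c)/\rho_i$ are therefore divisible by $n$, so it is an $n$th power up to sign. Thus $(\Phi_i(\xi_q)/\rho_i)^2\in\Q_q^{\star n}$. As $n$ is arbitrary, $\Phi_i(\xi_q)=\pm\rho_i$.

By the claim, all the $\xi_q$ lie on one finite subscheme $Z_0\subset R$. All the $x_v$ then lie on the image of $Z_0\otimes_\Q k$ under the projection $R\otimes_\Q k\to V$.
\end{proof}

\section{Divisibility of Kummer classes}\label{secdiv}

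We keep the notation of \S\ref{seclocal}. Let $f\colon X\to E$ be a nonconstant morphism to an elliptic curve over $k$, and let $Q=f(x)\in E(F)$. Let $O\subseteq\End_k(E)$ be a subring which is either $\Z$ or the ring of integers of an imaginary quadratic field, and let $h$ be its class number. Fix a friendly place $v_0$ of odd residue characteristic $p$, and set
$$r=hd+1.$$

\begin{thm}\label{divis}
Assume that $f(W)$ does not meet $E[p^r]$ and that $Q_{v_0}\in E(k_{v_0})$ has infinite order. Then there are only finitely many ideals $\fa\subseteq O$ prime to $p$ such that $\kappa(Q)\in\fa H^1(k,TE)$.
\end{thm}

\begin{proof}
Suppose there are infinitely many. The set of these ideals is stable under taking divisors and under products of coprime ideals. So it contains either all powers of some prime ideal, or infinitely many prime ideals in a single ideal class. In the first case we take the powers whose exponent is divisible by $h$. In the second we take the products of $h$ distinct primes of that class. In both cases the ideals so obtained are principal.

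By \eqref{divide}, we thus obtain an infinite set $\Pi\subset O$ of elements $\pi$ prime to $p$, each with the following two properties:
\begin{enumerate}
\item[(a)] at most $h$ prime numbers divide $\deg\pi$;
\item[(b)] there exists $R\in E(F)$ with $\pi R=Q$.
\end{enumerate}
We shall show that all these points $R$ lift to finitely many curves of genus $\geq2$.

For $1\leq j\leq r$, let $D_j\subset E$ be the divisor of points of exact order $p^j$. Its degree $e_j=p^{2j-2}(p^2-1)$ is even and at least $8$. The sum of its points is zero, so there is $g_j\in k(E)^\star$ with divisor $D_j-e_j[0]$. For $c\in k^\star$, let $Y_{j,c}\to E$ be the double cover given by $cz^2=g_j$. It is branched exactly along $D_j$, and therefore has genus $1+e_j/2\geq2$.

Let $T\in E(F)$ be either $Q$ or one of the points $R$ of (b). The image of $W'$ under a morphism $X'\to E$ representing $T$ avoids $E[p^r]$, since this is true of $Q$. By \eqref{kummer}, there is $c_j(T)\in k^\star$ such that
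\begin{equation}\label{cj}
g_j(T)\in c_j(T)F^{\star2}.
\end{equation}
Thus $T$ lifts to an $F$-point of $Y_{j,c_j(T)}$.

Choose a finite set $S$ of places of $k$, independent of $\pi$, which contains the places dividing $2p\infty$ and is so large that the following conditions hold.
\begin{itemize}
\item The curve $E$ extends to an elliptic curve $\sE$ over the ring of $S$-integers.
\item For each $j$, the divisor of $g_j$ on $\sE$ is $\sD_j-e_j[0]$, where $\sD_j$ is the closure of $D_j$.
\item For each $j$, the element $c_j(Q)$ is an $S$-unit.
\end{itemize}
The $\sD_j$ are then \'etale over the base and pairwise disjoint. Every $\pi\in\Pi$ maps $\sD_j$ to itself.

\begin{lem}\label{even}
Let $\pi\in\Pi$ and $R\in E(F)$ satisfy $\pi R=Q$. There exists $j\in\{1,\dots,r\}$ such that $v(c_j(R))$ is even for all $v\notin S$.
\end{lem}

\begin{proof}
By (a), at most $hd$ places outside $S$ divide $\deg\pi$. At each of them, the reduction of $Q_v$ lies on at most one of the $\sD_j$. Since $r>hd$, we can choose $j$ so that
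\begin{equation}\label{choice}
\text{the reduction of $Q_v$ does not lie on $\sD_j$, for any $v\notin S$ dividing $\deg\pi$.}
\end{equation}

Fix $v\notin S$. Let $\nu\colon F^\star\to\Gamma$ be the valuation obtained by composing the place $F\to k_v\cup\{\infty\}$ with $v$, and let $F_\nu^\circ$ be its valuation ring. The elements of $F$ whose specialisation is finite and nonzero have their values in a convex subgroup of $\Gamma$. This subgroup is $v(k_v^\star)=v(k^\star)=\Z$. Hence, for $c\in k^\star$, the integer $v(c)$ is even if and only if $\nu(c)\in2\Gamma$.

Let $T\in\{Q,R\}$, regarded as a point of $\sE(F_\nu^\circ)$. The closed point maps to the reduction of $T_v$. For an effective divisor $\sD$ on $\sE$, let $(T\cdot\sD)\in\Gamma_{\geq0}$ be the value of $\nu$ on the pullback of a local equation for $\sD$. This makes sense because $T$ is not a constant point. We have $\nu(g_j(T))=(T\cdot\sD_j)-e_j(T\cdot[0])$, and $e_j$ is even. In view of \eqref{cj},
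\begin{equation}\label{parity}
v(c_j(T))\text{ is even}\iff (T\cdot\sD_j)\in2\Gamma.
\end{equation}
In particular $(Q\cdot\sD_j)\in2\Gamma$, by the choice of $S$.

If the reduction of $R_v$ does not lie on $\sD_j$, then $(R\cdot\sD_j)=0$. If it does, then so does the reduction of $Q_v=\pi R_v$, and \eqref{choice} shows that $v$ does not divide $\deg\pi$. The divisor $\pi^\star\sD_j$ is then finite and \'etale over the local ring at $v$, and it contains $\sD_j$ as an open and closed subscheme. Therefore
$$(R\cdot\sD_j)=(R\cdot\pi^\star\sD_j)=(Q\cdot\sD_j)\in2\Gamma.$$
In both cases \eqref{parity} shows that $v(c_j(R))$ is even.
\end{proof}

We return to the proof of the theorem. Only finitely many classes in $k^\star/k^{\star2}$ have even valuation at all places outside $S$. By Lemma~\ref{even}, each of the points $R$ therefore lifts to an $F$-point of one of finitely many curves $Y_{j,c}$. By Lemma~\ref{mordell}, their specialisations $R_{v_0}$ form a finite subset of $E(k_{v_0})$.

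As $\Pi$ is infinite, there are $\pi\neq\pi'$ in $\Pi$ and $y\in E(k_{v_0})$ with $\pi y=\pi'y=Q_{v_0}$. Then $y$ is killed by the isogeny $\pi-\pi'$. So $Q_{v_0}$ has finite order, contrary to our assumption.
\end{proof}

\section{Curves covering an elliptic curve of rank one}\label{secmain}

\begin{thm}\label{main}
Let $X$ be a smooth, proper and geometrically connected curve over a number field $k$, admitting a nonconstant morphism to an elliptic curve $E$ over $k$. Assume that the Tate--Shafarevich group of $E$ is finite and that $E(k)$ has rank at most one as a module over $\End_k(E)$. Then:
\begin{enumerate}
\item[(i)] every section of $G_{k(X)}\to G_k$ is geometric;
\item[(ii)] there is a dense open subset $U\subseteq X$ such that, for every dense open subset $W\subseteq U$, every Selmer section of $\pi_1(W)\to G_k$ is geometric.
\end{enumerate}
\end{thm}

The proof rests on two lemmas, in which we use the notation fixed at the start of \S\ref{secdiv}. Write $\hat O=O\otimes\Zhat=\prod_\fp O_\fp$. For finite $v$, the group $E(k_v)$ is a profinite $\hat O$-module, and the Kummer map $E(k_v)\to H^1(k_v,TE)$ is injective and $\hat O$-linear.

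An effective divisor on $E$ supported on torsion points is proportional to $[0]$ in $\Pic(E)\otimes\Q$. Theorem~\ref{integral} therefore applies to the pullbacks by $f$ of any $d+1$ disjoint nonzero divisors of this kind which avoid $f(W)$.

\begin{lem}\label{vanish}
Let $\fp$ be a maximal ideal of $O$ such that $f(W)$ does not meet $E[\fp^{d+1}]$. If the $\fp$-primary component of $\kappa(Q)$ vanishes, then $s$ has finite support.
\end{lem}

\begin{proof}
For every finite $v$, the $\fp$-primary component of $Q_v$ vanishes. So does that of its reduction, if $E$ has good reduction at $v$. Hence $Q_v$ is never a nonzero point of $E[\fp^{d+1}]$. At a good place not dividing the norm of $\fp$, reduction is injective on $E[\fp^{d+1}]$, so $Q_v$ is not congruent to such a point either. Theorem~\ref{integral} applies to the pullbacks of the divisors $E[\fp^{j+1}]\setminus E[\fp^j]$ for $0\leq j\leq d$.
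\end{proof}

\begin{lem}\label{line}
Assume that $f(W)$ does not meet $E[p^r]$. If $\kappa(Q)=\alpha\,\delta(P)$ for some $\alpha\in\hat O$ and $P\in E(k)$, then $s$ has finite support.
\end{lem}

\begin{proof}
We have $Q_v=\alpha P$ for all finite $v$. If $P$ has finite order, the $Q_v$ lie in the finite set $OP$ and we are done. If $\alpha_\fp=0$ for some $\fp$ dividing $p$, then Lemma~\ref{vanish} applies, since $E[\fp^{d+1}]\subseteq E[p^r]$. We may thus assume that $P$ has infinite order and that $\alpha_\fp\neq0$ for all $\fp\mid p$.

The action of $O$ on the tangent space of $E$ gives an embedding $O\to k$. It extends to a continuous map $\iota\colon\hat O\to k_{v_0}$, which factors through an embedding of $O_\fp$ for some $\fp\mid p$. Applying the $v_0$-adic logarithm of $E$, we find $\log Q_{v_0}=\iota(\alpha)\log P\neq0$. So $Q_{v_0}$ has infinite order.

By Theorem~\ref{divis}, only finitely many ideals prime to $p$ divide $\alpha$. It follows that $\alpha_\fq$ is nonzero for every $\fq$ and is a unit for almost every $\fq$. Hence $\alpha$ divides some integer $n\geq1$ in $\hat O$, and
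$$nP\in\hat O\,Q_v\qquad\text{for all finite }v.$$
If $Q_v$ were killed by $p^r$, then $P$ would be killed by $np^r$, which is impossible. If $v$ is a good place and the reduction of $Q_v$ is killed by $p^r$, then the nonzero rational point $np^rP$ reduces to the origin modulo $v$. This happens for only finitely many $v$. Theorem~\ref{integral} now applies to the pullbacks of the divisors $E[p^{j+1}]\setminus E[p^j]$ for $0\leq j\leq d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The hypotheses on $E$ are invariant under isogenies defined over $k$. We may therefore assume that $O=\End_k(E)$ is a maximal order. Choose $P\in E(k)$ and $m\geq1$ such that $mE(k)\subseteq OP$. Let $f_0\colon X\to E$ be a nonconstant morphism, and set
$$f=mf_0,\qquad U=X\setminus f^{-1}(E[p^r]).$$
Let $W$ be a dense open subset of $U$ or the generic point of $X$, and let $s$ be a Selmer section of $\pi_1(W)\to G_k$. By \eqref{sha}, the class $\kappa(f_0(x))$ lies in $E(k)\otimes\Zhat$. Hence $\kappa(Q)=m\,\kappa(f_0(x))$ lies in $\hat O\,\delta(P)$. By Lemmas~\ref{line} and~\ref{support}, the section $s$ is geometric. This proves (ii). It also proves (i), since birational sections are Selmer.
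\end{proof}

When $X=E$ and $\End_k(E)$ is maximal, the proof shows that one may take $U=E\setminus E[mp^{hd+1}]$. In rank one, this hyperbolic curve has infinitely many rational points.

\begin{cor}\label{heegner}
Let $E$ be an elliptic curve over $\Q$, and let $k$ be a compositum of quadratic fields. If $L(E/k,z)$ vanishes to order at most one at $z=1$, then the conclusions of Theorem~\ref{main} hold for every curve over $k$ which maps onto $E\otimes_\Q k$.
\end{cor}

\begin{proof}
The Weil restriction of $E\otimes_\Q k$ is isogenous to a product of quadratic twists of $E$, whose analytic ranks add up to at most one. By modularity and the work of Gross--Zagier \cite{gz} and Kolyvagin \cite{kolyvagin}, an elliptic curve over $\Q$ of analytic rank at most one has that same Mordell--Weil rank and has finite Tate--Shafarevich group. The hypotheses of Theorem~\ref{main} are therefore satisfied.
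\end{proof}

For example, the birational section conjecture holds for the curve $y^2+y=x^3-x$ over $\Q(\sqrt{-7})$, which has infinitely many rational points.

The elliptic curve in Theorem~\ref{main} need not be defined over $k$.

\begin{cor}\label{twist}
Let $X$ be a smooth, proper and geometrically connected curve over a number field $k$, and let $A$ be a quotient of its Jacobian. Assume that $A(k)$ has rank at most one, that the Tate--Shafarevich group of $A$ is finite, and that $A\otimes_k\kbar$ has an elliptic quotient. Then every birational section of $X$ is geometric.
\end{cor}

\begin{proof}
Choose a morphism $g\colon X\to A$ whose image lies in no translate of a proper abelian subvariety over $\kbar$. By \eqref{sha}, after replacing $g$ with a multiple, we have $\kappa(g(x))=\alpha\,\delta(P)$ with $\alpha\in\Zhat$ and $P\in A(k)$. Let $L/k$ be a finite extension over which there is a surjection $\varphi\colon A\otimes_kL\to E$ onto an elliptic curve.

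The restriction of $s$ to $G_L$ is a birational section of $X\otimes_kL$ with fixed field $F\otimes_kL$. We endow it with the local points induced by those of $s$. The morphism $f=\varphi g$ is nonconstant, and $\kappa(f(x))=\alpha\,\delta(\varphi(P))$. By Lemma~\ref{line}, applied over $L$ with $O=\Z$, this restriction has finite support. Then $s$ has finite support too, and Lemma~\ref{support} concludes the proof.
\end{proof}

In arbitrary rank, the same circle of ideas shows that a single $\ell$-adic Kummer class decides whether a birational section is geometric.

\begin{thm}\label{oneprime}
Let $f\colon X\to E$ be a nonconstant morphism to an elliptic curve over a number field $k$, and let $\ell$ be a prime number. A birational section of $X$ is geometric if and only if the image of $\kappa(f(x))$ in $H^1(k,V_\ell E)$ comes from $E(k)\otimes\Q$.
\end{thm}

\begin{proof}
If the section is geometric, a point of $X_s(k)$ specialises $f(x)$ to some $P\in E(k)$, and the proof of Lemma~\ref{torsor} shows that $\kappa(f(x))=\delta(P)$. Conversely, suppose that the condition holds. There are then $m\geq1$ and $P\in E(k)$ such that the $\ell$-primary component of $\kappa(mf(x)-P)$ vanishes. Apply Lemma~\ref{vanish} to the morphism $mf-P$, with $O=\Z$, and then Lemma~\ref{support}.
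\end{proof}

\begin{rmks}\label{final}
(i) Assume the $p$-adic section conjecture for proper curves of genus $\geq2$, as announced in \cite{openai}. Then the word ``Selmer'' can be removed from Theorem~\ref{main}~(ii), so that Grothendieck's section conjecture holds for every dense open subset $W\subseteq U$. Indeed, let $s$ be any section of $\pi_1(W)\to G_k$. Its neighbourhoods of genus $\geq2$ are cofinal, since $Q$ lifts to an $F$-point of some $Y_{1,c}$. Each of them carries a section. It therefore has points over all $p$-adic completions of $k$, and over the real ones by \cite[Cor.~3.13]{mochizuki}. Thus $s$ is Selmer. No other statement in this paper depends on \cite{openai}.

(ii) The birational section conjecture for $\mathbf P^1_k$ implies it for all curves over $k$. Theorem~\ref{main} puts a strong constraint on a possible counterexample $s$. For any separable cubic polynomial $\varphi\in k[t]$, \eqref{kummer} gives $\varphi\in cF^{\star2}$ for some $c\in k^\star$, so the elliptic curve $cy^2=\varphi(t)$ is a neighbourhood of $s$. \emph{Every} curve obtained in this way must have rank at least two or an infinite Tate--Shafarevich group. We cannot rule this out, because we have no control over $c$.

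(iii) The hypothesis on the rank enters only through the assumption of Lemma~\ref{line}. Theorem~\ref{divis} holds in any rank. In rank $\geq2$, however, the vanishing of $Q_v$ modulo $v$ imposes only one linear condition on $\kappa(Q)$, and need not make it divisible. We do not know whether Theorem~\ref{main} extends to that case.
\end{rmks}

\end{document}
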